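\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Null controllability and oscillatory boundaries]{Null controllability of the heat equation in plane domains with very highly oscillatory boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how much boundary regularity is needed to control the heat equation in a bounded plane domain. If the boundary is of class $C^{0,\gamma}$ with $\gamma>1/2$, we prove that every solution of the Neumann or Dirichlet problem can be driven to zero, in any time, from any set of positive measure. This covers all plane Lipschitz domains. For the Neumann problem the exponent $1/2$ is critical. We exhibit a comb-like domain, of class $C^{0,\gamma}$ for every $\gamma<1/2$, in which null controllability fails in every time, even if the control acts everywhere outside a neighborhood of one boundary point.
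\end{abstract}
\maketitle

\section{Introduction}

We are concerned with the controlled heat equation
\begin{equation}\label{heat}
\left\{
\begin{gathered}
u_t-\Delta u=\mathbf 1_\omega h\quad\textrm{ in }\Omega\times(0,T),\\
\frac{\partial u}{\partial N}=0\quad\textrm{ on }\partial\Omega\times(0,T),
\end{gathered}
\right.
\end{equation}
and with its Dirichlet counterpart, where $\Omega\subset\R^2$ is a bounded domain and $\omega\subset\Omega$. The equation is \emph{null controllable} from $\omega$ in time $T$ if for every initial datum in $L^2(\Omega)$ there is $h\in L^2(\omega\times(0,T))$ such that $u(T)=0$. We ask how rough $\partial\Omega$ may be before this property is lost.

Null controllability was proved on an interval by Fattorini and Russell \cite{FR}, and in smooth domains by Lebeau and Robbiano \cite{LR} and by Fursikov and Imanuvilov \cite{FI}. Burq and Moyano \cite{BM} treat both boundary conditions for $W^{2,\infty}$ boundaries. The closest result to ours is due to Apraiz, Escauriaza, Wang and Zhang \cite{AEWZ}. They control the Dirichlet problem from sets of positive measure in Lipschitz domains that are \emph{locally star-shaped}, a class which contains polygons, convex domains and $C^1$ domains.

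This leaves open whether the heat equation is null controllable in every Lipschitz domain, and what happens below Lipschitz regularity. As far as we know, neither question has been answered, even in the plane. Flattening a Lipschitz boundary produces coefficients that are merely bounded, so the usual Carleman estimates are lost. In one space dimension such coefficients were handled in \cite{AE}.

We answer the first question in the plane, and for \eqref{heat} we find the critical H\"older exponent. Null controllability holds in every $C^{0,\gamma}$ domain with $\gamma>1/2$ (Theorem \ref{main}), and it may fail for every $\gamma<1/2$ (Theorem \ref{main2}).

Our starting point is the work of Arrieta and Pereira \cite{AP} on the Neumann problem in thin domains whose boundary has teeth of height $\eps$ and width $\eps^\alpha$, $\alpha>1$. They showed that the teeth enter the limit equation through their mass, and add nothing to the diffusion. Their proof needs no extension operator. They cut the oscillating layer into columns of width $\eps^\alpha$, integrate along vertical lines, and use test functions that are almost constant on each tooth.

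We use this idea in both directions. A $C^{0,\gamma}$ graph has teeth of this kind at every scale, with $\alpha=1/\gamma$. For eigenvalues of size $\eps^{-2}$, the layer of depth $\eps$ therefore acts as a row of at most $C\eps^{-\alpha}$ point masses. We build a Carleman weight in which each of these masses costs a bounded amount. Conversely, a weight that is constant on each tooth shows that heat placed with alternating signs in a row of teeth leaves only an exponentially small trace elsewhere. In both cases a factor of order $\exp(\eps^{-\alpha})$ competes with the dissipation $\exp(-T\eps^{-2})$, which explains the threshold $\alpha=2$.

Several other ingredients are borrowed. Coverings of H\"older domains by thin cells were used by Netrusov and Safarov \cite{NS}, who found the same exponent $1/2$ for the Neumann Weyl law in the plane. Our weighted inequality is derived from H\"ormander's $\bar\partial$ estimate \cite{Ho}. Planar Carleman weights with many charges appear in Donnelly and Fefferman \cite{DF}, and the equation that defines our weight is the one studied in \cite{KW}. The final iteration is that of \cite{LR}, in the telescoping form of Miller \cite{Mi}; a logarithmic gain is known to suffice for it \cite{DM}. The counterexample uses exponentially weighted energy estimates as in \cite{Da}. It is in the spirit of the localized solutions constructed for the Grushin and fractional heat equations in \cite{BCG,Ko}.

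Section \ref{basics} describes the two types of domains and states the theorems. Section \ref{estimate} contains the weighted inequality. Theorem \ref{main} is proved in Section \ref{graphs}, and Theorem \ref{main2} in Section \ref{comb}.

\section{Notation, basic facts and main results}\label{basics}

A domain is a connected open set. Let $L$ be the self-adjoint operator in $L^2(\Omega)$ given by the form $\int_\Omega|\nabla v|^2$ on $H^1(\Omega)$ (Neumann) or on $H^1_0(\Omega)$ (Dirichlet). Equation \eqref{heat} means $u_t+Lu=\mathbf 1_\omega h$. A norm without subscript is an $L^2$ norm. By duality \cite{DR}, null controllability from $\omega$ in time $T$ is equivalent to the existence of $C$ such that
\begin{equation}\label{obs}
\|e^{-TL}v\|^2\le C\int_0^T\|e^{-tL}v\|^2_{L^2(\omega)}\,dt\qquad\textrm{for all real }v\in L^2(\Omega).
\end{equation}

\medskip\noindent{\bf Type I. Domains bounded by H\"older graphs.}
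We say that $\Omega$ is of class $C^{0,\gamma}$ if the following holds.
\begin{itemize}
\item[(H)] Each boundary point has a neighborhood in which, in suitable orthonormal coordinates, $\Omega$ coincides with $\{x_2<g(x_1)\}$, where $|g(s)-g(s')|\le M|s-s'|^\gamma$.
\end{itemize}

\begin{theorem}\label{main}
Let $\Omega\subset\R^2$ be a bounded domain of class $C^{0,\gamma}$ with $\gamma>1/2$. Let $\omega\subset\Omega$ have positive measure and let $T>0$. Then the heat equation, with Neumann or with Dirichlet boundary conditions, is null controllable from $\omega$ in time $T$.
\end{theorem}

\begin{corollary}
The same conclusion holds in every bounded Lipschitz domain of the plane.
\end{corollary}

\medskip\noindent{\bf Type II. A comb-like domain.}
Let $\Theta$ be the $1$-periodic function equal to $\max\{0,1-|4s-2|\}$ on $[0,1]$. For $k\ge1000$ put
$$
\eps_k=2^{-k},\qquad l_k=k^{-3}4^{-k},\qquad a_k=200\sum_{j\ge k}j^{-2},\qquad c_k=\frac{a_k+a_{k+1}}2 .
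$$
Let $G(x_1)=\eps_k\Theta((x_1-c_k)/l_k)$ on $[a_{k+1},a_k]$, and $G=0$ elsewhere. Define
\begin{equation}\label{combdomain}
\Omega=\{(x_1,x_2)\;|\;-1<x_1<1,\ -1<x_2<G(x_1)\}.
\end{equation}

\begin{theorem}\label{main2}
The domain \eqref{combdomain} is of class $C^{0,\gamma}$ for every $\gamma<1/2$. If $\omega\subset\Omega$ is measurable and $0\notin\overline\omega$, then the Neumann problem \eqref{heat} is not null controllable from $\omega$ in any time $T>0$.
\end{theorem}

\begin{remark}
We do not decide the borderline case $\gamma=1/2$, and we do not claim that $1/2$ is critical for the Dirichlet problem. The proof of Theorem \ref{main} uses conformal maps, so it does not address Lipschitz domains in higher dimensions.
\end{remark}

We will use three known facts.
\begin{itemize}
\item[(F1)] For a bounded domain satisfying (H), the embedding $H^1(\Omega)\subset L^2(\Omega)$ is compact \cite[Chapter V]{EE}. Hence $L$ has discrete spectrum, and $\|v\|\le C(\|\nabla v\|+\|v\|_{L^2(K)})$ for any fixed nonempty open $K\subset\Omega$.
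\item[(F2)] (Koebe, see \cite{Po}.) If $F$ is univalent in $B(z,r)$, its image contains $B(F(z),r|F'(z)|/4)$, and $|F'|\le C|F'(z)|$ in $B(z,r/3)$.
\item[(F3)] (\cite{Ve}, see also \cite{AEWZ}.) Let $|\partial^\mu v|\le A\,R^{-|\mu|}|\mu|!$ in $B(x,2r)$ for all multi-indices $\mu$, and let $E\subset B(x,r)$ have positive measure. Then $\sup_{B(x,r)}|v|\le CA^{1-\theta}\|v\|_{L^1(E)}^\theta$, where $C$ and $\theta\in(0,1)$ depend only on $r$, $R$ and $|E|$.
\end{itemize}

Let $\cH_\lambda$ be the real span of the eigenfunctions of $L$ with eigenvalue at most $\lambda$.

\begin{lemma}\label{interior}
Let $K\Subset\Omega$ be open and let $|\omega|>0$. There are $C$ and $\theta>0$, independent of $\lambda$, such that
$$
\|v\|_{H^1(K)}\le Ce^{\sqrt\lambda}\,\|v\|_{L^2(\omega)}^\theta\qquad\textrm{for }v\in\cH_\lambda,\ \|v\|\le1 .
$$
\end{lemma}

\begin{proof}
The function $\cosh(x_3\sqrt L)v$ is harmonic in $\Omega\times(-1,1)$, with $L^2$ norm at most $2e^{\sqrt\lambda}$. So $v$ satisfies the hypothesis of (F3), with $A=Ce^{\sqrt\lambda}$, on each compact subset of $\Omega$. Apply (F3) in a small disc centered at a density point of $\omega$, and then along finitely many chains of overlapping discs. This bounds $\sup|v|$ in a neighborhood of $\overline K$. The gradient is bounded by interpolating with the second derivatives.
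\end{proof}

\section{A weighted estimate}\label{estimate}

We work on the cylinder $Z=\C/P\Z$, where $P\ge10$. We write $y=\operatorname{Im}z$, $Z_a=\{|y|<a\}$ and $Z_a^+=\{0<y<a\}$, and $|z-z'|$ is the distance in $Z$. Given a positive function $\nu$, we set
$$
\|v\|_\nu^2=\int_{Z_3}\big(|\nabla v|^2+\nu v^2\big).
$$

\begin{lemma}\label{carleman}
There are absolute constants $\delta_0,C_0>0$ with the following property. Let $\varphi$ and $\nu\ge1$ be smooth real functions in $Z_4$ such that
\begin{equation}\label{weight}
\Delta\varphi=\nu,\qquad \Delta\log\nu\le\nu .
\end{equation}
Let $V=V_1+V_2$ in $Z_3$, where $V_1,V_2\ge0$ satisfy
\begin{equation}\label{V12}
\int_{Z_3}V_1v^2\le\delta_0\|v\|_\nu^2\quad\textrm{for all }v\in H^1_0(Z_3),\qquad V_2^2\le\delta_0^2\,\nu|\nabla\varphi|^2 .
\end{equation}
Suppose that the real functions $U,W\in H^1(Z_3)$ and $F\in L^2(Z_3)$ vanish outside $Z_2$, and that $-\Delta U=VW+F$ in distributions. Then
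$$
\|e^\varphi\nabla U\|\le\tfrac12\|e^\varphi\nabla W\|+C_0\|e^\varphi F\| .
$$
\end{lemma}

\begin{proof}
For a smooth real $\phi$, let $D_\phi=e^{-\phi}\bar\partial e^\phi=\bar\partial+\phi_{\bar z}$. Its formal adjoint is $D_\phi^*=-\partial+\phi_z$, and their commutator is $\frac12\Delta\phi$. Thus
\begin{equation}\label{comm}
\|D_\phi^*q\|^2=\|D_\phi q\|^2+\frac12\int\Delta\phi\,|q|^2,\qquad q\in C_c^\infty(Z_3;\C).
\end{equation}

Fix $g\in C_c^\infty(Z_3;\C)$ with $\|e^{-\varphi}g\|\le1$. We first solve $\bar\partial p_0=g$ by the method of \cite{Ho}. Take $\phi=\varphi-\frac12\log\nu$, so that $\Delta\phi\ge\nu/2$ by \eqref{weight}. By \eqref{comm},
$$
|\langle e^{-\phi}g,q\rangle|\le\|\sqrt\nu\,q\|\le2\|D_\phi^*q\|
$$
for every test function $q$. The Hahn--Banach theorem gives $\xi$ with $D_\phi\xi=e^{-\phi}g$ and $\|\xi\|\le2$. Then $p_0=e^\phi\xi$ satisfies $\bar\partial p_0=g$, so it is smooth, and $\|\sqrt\nu\,e^{-\varphi}p_0\|\le2$.

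Multiply $p_0$ by a fixed smooth function of $y$ that equals $1$ on $[-2,2]$ and has compact support in $(-3,3)$. Call the product $p$, and let $q=e^{-\varphi}p$. Since $\nu\ge1$, we have $\|D_\varphi q\|+\|\sqrt\nu\,q\|\le C$. Now \eqref{comm}, used with $\varphi$, gives $\|D_\varphi^*q\|\le C$. From the identity $\bar\partial|q|^2=\bar q\,D_\varphi q-q\,\overline{D_\varphi^*q}$ we get $|\nabla|q||\le|D_\varphi q|+|D^*_\varphi q|$. Hence
\begin{equation}\label{qbound}
\big\||q|\big\|_\nu\le C .
\end{equation}

Next, put $v=e^\varphi W$. An integration by parts gives
\begin{equation}\label{Wid}
\|e^\varphi\nabla W\|^2=\|\nabla v-v\nabla\varphi\|^2=\|v\|_\nu^2+\|v\nabla\varphi\|^2 .
\end{equation}
We test the equation with $p$, noting that $\int\nabla U\cdot\nabla p=4\int\partial U\,\bar\partial p=4\int g\,\partial U$. By \eqref{V12}, \eqref{qbound} and \eqref{Wid},
\begin{align*}
4\Big|\int g\,\partial U\Big|&\le\int(V_1+V_2)|v||q|+\int e^\varphi|F||q|\\
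&\le C\big(\delta_0\|v\|_\nu+\delta_0\|v\nabla\varphi\|+\|e^\varphi F\|\big)
\le 2C\delta_0\|e^\varphi\nabla W\|+C\|e^\varphi F\| .
\end{align*}
The supremum of the left side over $g$ is $2\|e^\varphi\nabla U\|$. It remains to choose $\delta_0$ small.
\end{proof}

We now produce densities $\nu$ that satisfy the second condition in \eqref{weight} and are large on prescribed discs. Fix a smooth function $w_*$ on $\C$ equal to $\log\big(8/(|z|^2-1)^2\big)$ for $|z|\ge2$. There $\Delta w_*=e^{w_*}$, so we can fix $\sigma_*\in C_c^\infty(B(0,3))$ with $\sigma_*\ge0$ and $-\Delta w_*+e^{w_*}\le\sigma_*$. We write
$$
\sigma_{z_0,\rho}(z)=\rho^{-2}\sigma_*\big((z-z_0)/\rho\big).
$$

\begin{lemma}\label{liouville}
Let $s_0\ge4$, and let $\sigma\ge s_0$ be smooth in $Z$ and equal to $s_0$ for $|y|\ge4$. There is a smooth $w$ in $Z_5$ with
$$
-\Delta w+e^w=\sigma,\qquad s_0\le e^w\le\max\sigma,
$$
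which has the following properties, with absolute constants $c,C>0$.
\begin{itemize}
\item[(i)] If $z_0\in Z_1$, $0<\rho\le1/2$ and $\sigma\ge\sigma_{z_0,\rho}$, then $e^w\ge c\rho^{-2}$ in $B(z_0,\rho)$.
\item[(ii)] If $z_0\in Z_3$ and $\sigma\le\Lambda$ in $B(z_0,2\Lambda^{-1/2})$, then $|\nabla w(z_0)|\le C\Lambda^{1/2}\log\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Identify $y=5$ with $y=-5$. On the resulting torus, the constants $\log s_0$ and $\log\max\sigma$ are a subsolution and a supersolution. So there is a smooth solution between them. The operator $-\Delta w+e^w$ obeys the comparison principle.

For (i), the function $w_0=w_*((z-z_0)/\rho)-2\log\rho$ is a subsolution in $B(z_0,1)$. On the boundary of this disc, $e^{w_0}=8\rho^2/(1-\rho^2)^2\le4\le e^w$. Hence $w\ge w_0$ in the disc.

For (ii), let $R=\Lambda^{-1/2}$ and $z_1\in B(z_0,R)$. The function $\log\big(9R^2/(R^2-|z-z_1|^2)^2\big)$ is a supersolution in $B(z_1,R)$, and it tends to $+\infty$ at the boundary. Hence $e^{w(z_1)}\le9\Lambda$. So $0\le w\le\log(9\Lambda)$ and $|\Delta w|\le9\Lambda$ in $B(z_0,R)$. The interior gradient estimate for Poisson's equation gives (ii).
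\end{proof}

\section{Domains bounded by H\"older graphs}\label{graphs}

This section proves Theorem \ref{main}. We may assume $1/2<\gamma<1$. Put
$$
\alpha=\frac1\gamma\in(1,2),\qquad\kappa=\frac1{\alpha-1}>1,\qquad m(\lambda)=\frac\lambda{(\log\lambda)^\kappa}+\lambda^{\alpha/2}.
$$
Throughout, $\lambda$ is large and constants do not depend on it.

\subsection{The oscillating layer in conformal coordinates}

By (H), $\partial\Omega$ is a finite union of disjoint Jordan curves. Fix one of them, $\Gamma$. Let $\mathcal R$ be a conformal map of the unit disc onto the component of $\widehat\C\setminus\Gamma$ that contains $\Omega$, and set $f(z)=\mathcal R(e^{2\pi iz/P})$. If $P$ is large, $f$ maps $\{0<y\le5\}\subset Z$ injectively into $\Omega$. We write $\Omega_a=f(Z_a^+)$, and we also regard $y$ as a function on $\Omega_5$.

Let $d(x)=\operatorname{dist}(x,\Gamma)$. Apply (F2) to $f$ in $B(z,y/4)$, and to a branch of $f^{-1}$ in $B(x,c\,d(x))$ with $c$ small. This gives
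\begin{equation}\label{koebe}
C^{-1}d(x)\le y|f'(z)|\le Cd(x),\qquad x=f(z),\ z\in Z_4^+ .
\end{equation}
In particular $|\partial_y\log d(f(z))|\le C/y$. Integrating, we find $\beta\ge1$ such that
\begin{equation}\label{poly}
d\ge c\,y^\beta,\qquad c\,y^\beta\le|f'|\le C/y\qquad\textrm{in }Z_4^+ .
\end{equation}

In a chart given by (H), centered at a point of $\Gamma$, we call $\tau(x)=g(x_1)-x_2$ the \emph{depth} of $x$. We set
$$
O_j=\{|x_1|<ja,\ 0<\tau(x)<ja\},\qquad j=1,2,3,
$$
with $a$ so small that $O_3\subset\Omega_1$. Fix finitely many charts whose sets $O_1$ cover $\Omega_\eta$ for all small $\eta$. The H\"older condition gives
\begin{equation}\label{depth}
c\,\tau^\alpha\le d\le\tau\qquad\textrm{in }O_2 .
\end{equation}

\begin{lemma}\label{projection}
In each chart the following hold.
\begin{itemize}
\item[(i)] $\tau\le C(\log\frac1y)^{-\kappa}$ in $O_2$.
\item[(ii)] For $z\in Z$ and $0<r\le1/2$, the projection of $O_2\cap f(B(z,r)\cap Z_1^+)$ on the $x_1$-axis has measure at most $C(\log\frac1r)^{-1-\kappa}$.
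\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{koebe} and \eqref{depth}, $|\nabla_x\log y|\le C\tau^{-\alpha}$ in $O_2$. Integrate along the vertical line down to depth $2a$, where $y\ge c$. We get $\log\frac1y\le C\tau^{1-\alpha}$, which is (i).

In (ii) we may assume that $r$ is small. If $\operatorname{Im}z\ge2\sqrt r$, then by \eqref{poly} the set has diameter at most $C\sqrt r$, and we are done.

Otherwise $y\le3\sqrt r$ in $B(z,\sqrt r)$. Let $v$ equal $1$ in $B(z,r)$ and $0$ outside $B(z,\sqrt r)$, and let it be harmonic in between. Its Dirichlet integral is $4\pi/\log\frac1r$. By (i), $v\circ f^{-1}$ vanishes in $O_2$ at depths greater than $\tau_1=C(\log\frac1r)^{-\kappa}$. On each vertical line over the projection it also takes the value $1$, so on that line $\int|\partial_{x_2}(v\circ f^{-1})|^2dx_2\ge1/\tau_1$. The Dirichlet integral is conformally invariant. Hence the projection has measure at most $4\pi\tau_1/\log\frac1r$.
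\end{proof}

For a constant $c_0\in(0,1)$ to be chosen, put
$$
\eps=c_0\lambda^{-1/2},\qquad\eta=\lambda^{-1/(100\beta)},\qquad\eta'=\lambda^{-1/4}.
$$
Note that $\eta\ge\lambda^{-0.01}$. The next lemma replaces the mass of $\Omega_\eta$ by masses placed on finitely many discs.

\begin{lemma}\label{cells}
For large $\lambda$ there is a finite family of discs $D_Q=B(z_Q,\rho_Q)$, $Q\in\cQ$, with the following properties. The constant $C_\Omega$ does not depend on $c_0$.
\begin{itemize}
\item[(i)] The discs $B(z_Q,3\rho_Q)$ lie in $Z^+_{\eta+\eta'}$, and no point belongs to more than $C_\Omega$ of them.
\item[(ii)] For $v\in H^1(Z_1^+)$,
$$
\lambda\int_{Z_\eta^+}|f'|^2v^2\le C_\Omega c_0^2\Big(\int_{Z_1^+}|\nabla v|^2+\sum_Q\rho_Q^{-2}\int_{D_Q}v^2\Big).
$$
\item[(iii)] If $B(z_Q,3\rho_Q)$ meets $\{y\ge\eta/2\}$, then $\rho_Q^{-2}\le C\lambda^{1.02}$.
\item[(iv)] For every $z\in Z$,
$$
\sum_Q\Big(1+\log^+\frac1{\max\{|z-z_Q|,\rho_Q\}}\Big)\le Cm(\lambda).
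$$
\end{itemize}
\end{lemma}

\begin{proof}
In each chart, and for each $i\ge0$, divide the $x_1$-axis into intervals $I$ of length
$$
\ell_i=\min\{\eps,(2^{i-1}\eps/M)^\alpha\}.
$$
We keep those that meet $[-a,a]$. The oscillation of $g$ on $I$ is at most $2^{i-1}\eps$. Put $g_I=\inf_Ig$. The \emph{cells of level} $0$ are the teeth
$$
Q=\{x_1\in I,\ g_I-2\eps<x_2<g(x_1)\}.
$$
The \emph{cells of level} $i\ge1$ are the rectangles
$$
Q=I\times\big(g_I-(j+1)\eps,\ g_I-j\eps\big),\qquad 2^{i-1}\le j<2^{i+1}.
$$
Up to null sets, level $0$ covers the depths below $2\eps$, and level $i\ge1$ covers the depths in $[2^i\eps,2^{i+1}\eps)$. In a cell of level $i$ we have $\tau\le2^{i+2}\eps$, and also $\tau\ge2^{i-1}\eps$ if $i\ge1$. So the cells have bounded overlap.

Let $\cQ$ consist of the cells, from all the charts, that meet the corresponding set $O_1\cap\Omega_\eta$. They lie in $O_2$, and they cover $\Omega_\eta$ up to a null set. By Lemma \ref{projection}(i), their levels satisfy $2^i\eps\le C(\log\lambda)^{-\kappa}$. Summing over these levels,
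\begin{equation}\label{count}
\sum_i\frac{2^i}{\ell_i}\le\sum_i\Big(\frac{2^i}\eps+C\,2^{i(1-\alpha)}\eps^{-\alpha}\Big)\le Cm(\lambda).
\end{equation}
In particular $\#\cQ\le Cm(\lambda)$.

Let $x_Q$ be the center of $Q$ or, at level $0$, of $I\times(g_I-2\eps,g_I)$. Define
$$
z_Q=f^{-1}(x_Q),\qquad\rho_Q=\frac{\ell_i}{24|f'(z_Q)|}.
$$
Since $B(x_Q,\ell_i/2)\subset Q$, (F2) gives
\begin{equation}\label{discs}
f(B(z_Q,3\rho_Q))\subset Q,\qquad f(D_Q)\supset B_Q:=B(x_Q,\ell_i/96),\qquad|f'|\le C\ell_i/\rho_Q\ \textrm{ in }D_Q .
\end{equation}

\emph{Proof of (i) and (iii).} Any two points of a cell can be joined in it by a path of length at most $C\eps$. By \eqref{poly}, $|\nabla_xy|\le C\lambda^{0.01}$ wherever $y\ge\eta/4$. So $\max\{y,\eta/4\}$ oscillates by less than $\eta'$ in each $Q\in\cQ$. With \eqref{discs}, this proves (i).

If $Q$ contains a point with $y\ge\eta/2$, then $\tau\ge c\lambda^{-0.01}$ at that point, by \eqref{poly} and \eqref{depth}. This forces $\ell_i=\eps$. Moreover $y(x_Q)\ge\eta/4$, so $\rho_Q^{-1}\le C/(\eps\eta)$. This proves (iii).

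\emph{Proof of (ii).} We write $v$ also for $v\circ f^{-1}$. Let $S\subset Q$ be the square of side $\ell_i$ centered at $x_Q$. Each vertical section of $Q$ is an interval of length at most $3\eps$ that crosses $S$. Integrating vertically, as in \cite{AP}, we get
$$
\int_Qv^2\le C\eps^2\int_Q|\partial_{x_2}v|^2+\frac{C\eps}{\ell_i}\int_Sv^2 .
$$
Poincar\'e's inequality gives $\int_Sv^2\le C\ell_i^2\int_S|\nabla v|^2+C\int_{B_Q}v^2$. Since $\ell_i\le\eps$, \eqref{discs} yields
$$
\int_Qv^2\,dx\le C\eps^2\Big(\int_{f^{-1}(Q)}|\nabla v|^2+\rho_Q^{-2}\int_{D_Q}v^2\Big)
$$
with an absolute constant $C$. Multiply by $\lambda$ and sum over $\cQ$.

\emph{Proof of (iv).} Let $n(r)$ be the number of $Q\in\cQ$ with $\max\{|z-z_Q|,\rho_Q\}\le r$. The sum in (iv) equals $\#\cQ+\int_0^1n(r)\,dr/r$. For a cell counted by $n(r)$ we have $B_Q\subset O_2\cap f(B(z,2r)\cap Z_1^+)$. So the projection of this last set fills at least $1/48$ of the interval $I$. Each interval of level $i$ carries at most $2^{i+1}$ cells. By Lemma \ref{projection}(ii) and \eqref{count},
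$$
n(r)\le C\Big(\log\frac1r\Big)^{-1-\kappa}m(\lambda),\qquad 0<r\le\frac14 .
$$
Integrating this bound, and using $n(r)\le\#\cQ$ for $r>1/4$, we obtain (iv).
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
We divide the argument into five steps.

\medskip\noindent{\bf (a). The weight.}
Choose a smooth even function $\sigma_0(y)$ with $\lambda^{3/4}\le\sigma_0\le\lambda^{9/8}$, such that
$$
\sigma_0=\lambda^{9/8}\ \textrm{ if }\ \big||y|-\eta\big|\le2\eta',\qquad
\sigma_0=\lambda^{3/4}\ \textrm{ if }\ \big||y|-\eta\big|\ge3\eta' .
$$
Let
$$
\sigma_1=\sum_Q\big(\sigma_{z_Q,\rho_Q}+\sigma_{\bar z_Q,\rho_Q}\big),\qquad\sigma=\sigma_0+\sigma_1 .
$$
Let $w$ be given by Lemma \ref{liouville} with $s_0=\lambda^{3/4}$.

Let $\psi_0(y)$ be the even solution of $\psi_0''=\sigma_0$ with $\psi_0(0)=0$. Let $\psi_1=E*\sigma_1$, where $E(z)=\frac1{2\pi}\log|\sin(\pi z/P)|$ is a fundamental solution of $\Delta$ in $Z$. Define
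$$
\nu=e^w,\qquad\varphi=\psi_0+\psi_1+w .
$$
Then $\Delta\varphi=\sigma+\Delta w=\nu$ and $\Delta\log\nu=\nu-\sigma\le\nu$. So \eqref{weight} holds.

In $Z_4$ we have $|\psi_0|\le C\lambda^{7/8}$. Since $|E(z)|\le C+\log^+(1/|z|)$ in $Z_5$, Lemma \ref{cells}(iv) gives $|\psi_1|\le Cm(\lambda)$ in $Z_4$. The same item with $z=z_Q$ gives $\log(1/\rho_Q)\le Cm(\lambda)$, so $0\le w\le\log\max\sigma\le Cm(\lambda)$. Therefore
\begin{equation}\label{size}
|\varphi|\le Cm(\lambda)\qquad\textrm{in }Z_4 .
\end{equation}

\medskip\noindent{\bf (b). The potential.}
Let $V$ be the even extension of $\lambda|f'|^2$ to $Z_3$. Let $V_1=V$ for $|y|\le\eta+\eta'$ and $V_1=0$ elsewhere, and let $V_2=V-V_1$. We check \eqref{V12}. By \eqref{poly},
\begin{equation}\label{Vbound}
V\le C\lambda^{1.02}\qquad\textrm{for }|y|\ge\eta .
\end{equation}

Lemma \ref{liouville}(i) gives $\nu\ge c\rho_Q^{-2}$ in $D_Q$ and in its mirror image. Using Lemma \ref{cells}(i) and (ii) in both halves of the cylinder, we obtain
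$$
\int_{Z_\eta}Vv^2\le Cc_0^2\|v\|_\nu^2,
$$
with $C$ independent of $c_0$. We fix $c_0$ so that $Cc_0^2\le\delta_0/2$.

If $\eta\le|\operatorname{Im}z_0|\le\eta+\eta'$, then $\sigma\ge\sigma_{z_0,\rho}$ for $\rho=(\max\sigma_*)^{1/2}\lambda^{-9/16}$. Hence $\nu(z_0)\ge c\lambda^{9/8}$. By \eqref{Vbound}, $V\le\delta_0\nu/2$ at these points. This proves the first condition in \eqref{V12}.

Now let $\eta+\eta'<y<3$. The kernel $E$ is increasing in $y$ for $y>0$, and the support of $\sigma_1$ lies below the point considered. So $\partial_y\psi_1\ge0$. Also $\psi_0'\ge\lambda^{3/4}\eta\ge\lambda^{0.74}$. By Lemma \ref{cells}(i) and (iii), $\sigma\le2\lambda^{9/8}$ for $|y|\ge\eta/2$. Thus $|\nabla w|\le C\lambda^{9/16}\log\lambda$ by Lemma \ref{liouville}(ii). It follows that $|\nabla\varphi|\ge\frac12\lambda^{0.74}$, and the same holds in the lower half. Wherever $V_2\ne0$ we therefore have
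$$
\nu|\nabla\varphi|^2\ge\tfrac14\lambda^{2.23},\qquad V_2^2\le C\lambda^{2.04}.
$$
This proves the second condition in \eqref{V12}.

\medskip\noindent{\bf (c). From the boundary to the interior.}
Let $v\in\cH_\lambda$ with $\|v\|=1$, and put $v_n=(L/\lambda)^nv$. Then
\begin{equation}\label{chain}
Lv_n=\lambda v_{n+1},\qquad\|v_n\|_{H^1(\Omega)}\le\sqrt{1+\lambda}.
\end{equation}
The function $v_n\circ f$ has finite Dirichlet integral, so it belongs to $H^1(Z_3^+)$. In the Dirichlet case its trace on $y=0$ vanishes, as one sees by approximating $v_n$ from $C_c^\infty(\Omega)$. Let $\tilde v_n\in H^1(Z_3)$ be its even extension in the Neumann case, and its odd extension in the Dirichlet case.

Take $p\in C_c^\infty(Z_3)$. Transplant its even and odd parts to $\Omega_3$, and extend them by zero. Both are bounded and have finite Dirichlet integral, and the odd part tends to zero at $\partial\Omega$. So they belong to $H^1(\Omega)$ and $H^1_0(\Omega)$, respectively. Testing \eqref{chain} with the appropriate one shows that $-\Delta\tilde v_n=V\tilde v_{n+1}$ in $Z_3$.

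Let $\chi(y)$ be smooth, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Then $U_n=\chi\tilde v_n$ satisfies
$$
-\Delta U_n=VU_{n+1}+F_n,\qquad F_n=-2\chi'\partial_y\tilde v_n-\chi''\tilde v_n .
$$
Fix an open set $K\Subset\Omega$ that contains $f(\{1\le y\le2\})$ for every component $\Gamma$, and that covers $\Omega$ together with the corresponding sets $\Omega_1$. Then $\|F_n\|\le C\|v_n\|_{H^1(K)}$. By Lemma \ref{carleman},
$$
\|e^\varphi\nabla U_n\|\le\tfrac12\|e^\varphi\nabla U_{n+1}\|+C_0\|e^\varphi F_n\| .
$$
By \eqref{chain}, the left side is bounded in $n$. So we may iterate, and \eqref{size} gives
$$
\|\nabla v\|_{L^2(\Omega_1)}\le e^{Cm(\lambda)}\sum_{n\ge0}2^{-n}\|v_n\|_{H^1(K)} .
$$
We add these inequalities over the components of $\partial\Omega$ and use (F1). The result is
\begin{equation}\label{iterates}
1\le e^{Cm(\lambda)}\sum_{n\ge0}2^{-n}\|v_n\|_{H^1(K)} .
\end{equation}

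\medskip\noindent{\bf (d). Observation of low frequencies.}
Let $N=N(\lambda)=\lceil C_1m(\lambda)\rceil$. By \eqref{chain}, if $C_1\ge1$ is large, the terms with $n>N$ contribute at most $1/2$ to \eqref{iterates}. Hence $\|v_n\|_{H^1(K)}\ge e^{-CN}$ for some $n\le N$. Since $N\ge\sqrt\lambda$, powers of $\lambda$ and the factor $e^{\sqrt\lambda}$ can be absorbed into $e^{CN}$.

Put $T_\lambda=N/\lambda$, and consider the entire function $H(s)=e^{-sT_\lambda L}v$. We have $H^{(n)}(0)=(-N)^nv_n$ and $n!\le N^n$. Cauchy's estimate gives
$$
\max_{|s|\le1}\|H(s)\|_{H^1(K)}\ge e^{-CN}.
$$
On the other hand, $\|H(s)\|_{H^1(K)}\le e^{CN}$ for $|s|\le2$. The function $\log\|H(s)\|_{H^1(K)}$ is subharmonic. In the slit disc $\{|s|<2\}\setminus[0,1]$, the harmonic measure of the slit is bounded below at the points with $|s|\le1$. The two-constants theorem therefore yields $s_1\in[0,1]$ with $\|H(s_1)\|_{H^1(K)}\ge e^{-CN}$.

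By Lemma \ref{interior}, $\|H(s_1)\|_{L^2(\omega)}\ge e^{-CN}$. The function $t\mapsto\|e^{-tL}v\|_{L^2(\omega)}$ has Lipschitz constant at most $\lambda$. So there is $C_2>0$ such that, for all large $\lambda$,
\begin{equation}\label{low}
\|v\|\le e^{C_2N(\lambda)}\int_0^{T_\lambda}\|e^{-tL}v\|_{L^2(\omega)}\,dt,\qquad v\in\cH_\lambda .
\end{equation}

\medskip\noindent{\bf (e). Summing over the frequencies.}
For large $j$, let $N_j=N(2^j)$ and $T_j=2^{-j}N_j$. Then $N_{j+1}\le2N_j$, and
$$
T_j\le C\big(j^{-\kappa}+2^{-j(1-\alpha/2)}\big).
$$
Because $\gamma>1/2$, we have $\kappa>1$ and $\alpha<2$, so $\sum T_j<\infty$. Put
$$
A=2C_2+1,\qquad t_j=(A+1)\sum_{i\ge j}T_i .
$$
We take $j$ so large that $T_j\le1$ and $t_j\le T$.

Let $u(t)=e^{-tL}v$ with $v\in L^2(\Omega)$, and let $\Pi$ be the orthogonal projection on $\cH_{2^j}$. Put $s=t_{j+1}+AT_j=t_j-T_j$. For $t\ge s$,
$$
\|(1-\Pi)u(t)\|\le e^{-AN_j}\|u(t_{j+1})\| .
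$$
Apply \eqref{low} to $\Pi u(s)$, and use $\|u(t_j)\|\le\|u(s)\|$. We obtain
$$
e^{-C_2N_j}\|u(t_j)\|\le\int_{t_{j+1}}^{t_j}\|u(t)\|_{L^2(\omega)}\,dt+2e^{-AN_j}\|u(t_{j+1})\| .
$$
Since $2e^{-AN_j}\le e^{-C_2N_{j+1}}$, these inequalities telescope. Hence
$$
\|u(T)\|\le\|u(t_j)\|\le e^{C_2N_j}\int_0^T\|u(t)\|_{L^2(\omega)}\,dt .
$$
This implies \eqref{obs}, and Theorem \ref{main} is proved.
\end{proof}

\section{Comb-like domains}\label{comb}

We turn to the domain \eqref{combdomain}.

\begin{proof}[Proof of Theorem \ref{main2}]
Put $N_k=k4^k$. The interval $[a_{k+1},a_k]$ has half-length $100k^{-2}=100N_kl_k$, so $G$ vanishes at its endpoints. On this interval, the $C^{0,\gamma}$ seminorm of $G$ is at most
$$
4\eps_kl_k^{-\gamma}=4k^{3\gamma}2^{-k(1-2\gamma)} .
$$
This is bounded in $k$ when $\gamma<1/2$, so $\Omega$ is of class $C^{0,\gamma}$.

We now construct data that violate \eqref{obs}. Fix $T$ and $k$. We write $\eps,l,N$ for $\eps_k,l_k,N_k$, and we measure $x_1$ from $c_k$.

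\medskip\noindent{\bf (a). Alternating data in a periodic comb.}
Let
$$
R=\{x_2<\eps\Theta(x_1/l)\},\qquad R_-=\{x_2<0\}.
$$
The shift $Sv(x)=v(x_1-l,x_2)$ is unitary in $L^2(R)$, and it commutes with the Neumann Laplacian of $R$.

Let $\phi\in H^1(R)$ be a multiple of $x_2$ in the triangular tooth over $(l/4,3l/4)$, and zero elsewhere. Normalize it by $\|\phi\|=1$, so that $\|\nabla\phi\|^2=6\eps^{-2}$. Define
$$
v=2^{-n}(1-S)^n\phi,\qquad n=64N .
$$
The translates of $\phi$ have disjoint supports. Hence
\begin{equation}\label{datum}
\|v\|^2=4^{-n}\sum_{i=0}^n\binom ni^2\ge\frac1{n+1},\qquad\|\nabla v\|^2=6\eps^{-2}\|v\|^2 .
\end{equation}

Let $u$ solve the Neumann heat equation in $R$ with datum $v$. The functions $u_j=(1+S)^ju$ solve the same equation. By the spectral theorem for $S$, for $1\le j\le N$,
\begin{equation}\label{decay}
\|u_j(t)\|\le\max_{0\le c\le1}(2c)^j(1-c^2)^{n/2}\le\big(2\sqrt{j/n}\big)^j\le4^{-j},
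\end{equation}
because the maximum is attained at $c^2=j/(j+n)$. Also $\|u_0(t)\|\le1$.

\medskip\noindent{\bf (b). A weight that is constant on each tooth.}
Let $\zeta(x_1)$ be the measure of the set of points $s$ that lie between $x_1$ and the interval $[0,66Nl]$ and satisfy $\Theta(s/l)=0$. In particular $\zeta=0$ on that interval. Define
$$
\psi(x)=\min\Big\{N,\ \frac{\zeta(x_1)+\max\{-x_2,0\}}{4l}\Big\}.
$$
This function has the following properties:
\begin{itemize}
\item both partial derivatives are bounded by $1/(4l)$, and $\nabla\psi=0$ in the teeth;
\item $\psi=0$ on the support of $u_j(0)$, for $0\le j\le N$;
\item $\psi=N$ if $|x_1|\ge74Nl$ or $x_2\le-74Nl$.
\end{itemize}
Put
$$
b_j=\int_{R_-}e^{2\psi}u_j^2,\qquad d_j=\int_Re^{2\psi}|\nabla u_j|^2 .
$$
Testing the equation for $u_j$ with $e^{2\psi}u_j$, we find
\begin{equation}\label{energy}
\frac d{dt}\|e^\psi u_j\|^2\le-d_j+4\int_R|\nabla\psi|^2e^{2\psi}u_j^2\le-d_j+\frac{b_j}{2l^2}.
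\end{equation}

In $R_-$, the function $(1-S)u_j$ is the integral of $\partial_{x_1}u_j$ over a horizontal segment of length $l$. Along this segment, $e^{2\psi}$ changes by a factor of at most $\sqrt e$. The identity $2u_j=(1-S)u_j+u_{j+1}$ therefore gives $2b_j\le\sqrt e\,l^2d_j+b_{j+1}$. Summing over $0\le j<N$,
$$
\sum_{j<N}b_j\le\sqrt e\,l^2\sum_{j<N}d_j+b_N .
$$
By \eqref{decay}, $b_N\le e^{2N}16^{-N}\le1$. Since $1-\sqrt e/2>1/6$, the sum of the inequalities \eqref{energy} yields
$$
\frac d{dt}\sum_{j<N}\|e^\psi u_j\|^2+\frac16\sum_{j<N}d_j\le\frac1{2l^2}.
$$
At $t=0$ the first sum is at most $2$, again by \eqref{decay}. Keeping only $j=0$, we obtain
\begin{equation}\label{agmon}
\sup_{0\le t\le T}\|e^\psi u\|^2+\int_0^T\|e^\psi\nabla u\|^2dt\le C_T\,l^{-2}.
\end{equation}

\medskip\noindent{\bf (c). Passing to the bounded domain.}
The domains $\Omega$ and $R$ coincide in $\{|x_1|<100Nl,\ x_2>-100Nl\}$. Choose a smooth $\chi$, supported in this set, with $0\le\chi\le1$ and $|\nabla\chi|\le C/l$, such that $\chi=1$ on $\{|x_1|\le74Nl,\ x_2\ge-74Nl\}$. For $\xi\in H^1(\Omega)$, test the equation for $u$ with $\chi\xi$. This gives
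$$
\int_\Omega\big(\partial_t(\chi u)\,\xi+\nabla(\chi u)\cdot\nabla\xi\big)=\int_\Omega\nabla\chi\cdot(u\nabla\xi-\xi\nabla u).
$$
We have $\psi=N$ wherever $\nabla\chi\ne0$. By \eqref{agmon}, the right side has norm at most $C_Tl^{-2}e^{-N}$ in $L^2(0,T;H^1(\Omega)')$. Since $\chi u(0)=v$, the usual energy estimate in $\Omega$ shows that
$$
\sup_{0\le t\le T}\|e^{-tL}v-\chi u(t)\|\le C_T\,l^{-2}e^{-N}.
$$

In the coordinates of \eqref{combdomain}, the set $\Omega\cap\operatorname{supp}\chi$ shrinks to the origin as $k\to\infty$. So it misses $\omega$ for large $k$, and then
\begin{equation}\label{upper}
\sup_{0\le t\le T}\|e^{-tL}v\|_{L^2(\omega)}\le C_T\,k^6\,16^k\exp(-k4^k).
\end{equation}
On the other hand, Jensen's inequality for the spectral measure of $v$, together with \eqref{datum}, gives
\begin{equation}\label{lower}
\|e^{-TL}v\|\ge e^{-6T\eps^{-2}}\|v\|\ge(64k4^k+1)^{-1/2}\exp(-6T4^k).
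\end{equation}
The ratio of the bound in \eqref{upper} to the bound in \eqref{lower} tends to zero as $k\to\infty$. Hence \eqref{obs} fails for every $T>0$.
\end{proof}

\end{document}
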